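\documentclass[reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate, mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fkQ}{\mathfrak{Q}}
\newcommand{\fkS}{\mathfrak{S}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[$L^2$ restriction for generic quadratic manifolds]{$L^2$ Fourier restriction for generic quadratic manifolds of arbitrary codimension}
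\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Stein--Tomas theorem for generic quadratic manifolds of every dimension and codimension, in the stronger form of a Frank--Sabin inequality for orthonormal systems. The ranges of both the Lebesgue and the Schatten exponent are optimal up to endpoints. In high codimension, where the classical argument breaks down, we reduce the problem to a Kakeya-type inequality applied to the ambiguity function. The testing condition for this inequality is verified by hand for one manifold, and is then propagated to almost every manifold by plurisubharmonicity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Fourier restriction for quadratic manifolds}

Let $k \geq 1$ and $1 \leq m \leq k(k+1)/2$, and write $n \coloneqq k+m$. Let $\fkQ$ be the vector space of $m$-tuples $Q = (Q_1, \dots, Q_m)$ of real symmetric $k \times k$ matrices, and set $Q_\tau \coloneqq \sum_j \tau_j Q_j$. Each $Q \in \fkQ$ defines a $k$-dimensional quadratic manifold in $\R^n$, with \textit{Fourier extension operator}
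\begin{equation*}
  \cE_Q g(y,\tau) \coloneqq \int_{\Omega} e^{2\pi i (y \cdot \xi + \frac12 Q_\tau \xi \cdot \xi)} g(\xi)\, \ud \xi, \qquad (y,\tau) \in \R^k \times \R^m,
\end{equation*}
where $\Omega \coloneqq [-\frac12,\frac12]^k$. By Knapp's example, $\cE_Q$ can map $L^2(\Omega)$ to $L^q(\R^n)$ only if
\begin{equation*}
  q \geq q_{k,m} \coloneqq 2 + \frac{4m}{k}.
\end{equation*}
For $m = 1$ and $Q_1$ invertible, the converse is the Stein--Tomas theorem.

For $m \geq 2$, the Fourier transform of the surface measure usually decays at different rates in different directions, and the slowest rate does not give the sharp exponent. Christ \cite{Christ} (for $m=2$) and Mockenhaupt \cite{Mockenhaupt} overcame this under the hypothesis
\begin{equation}\label{eq: CM}
  \int_{|\tau| \leq 1} |\det Q_\tau|^{-\gamma}\, \ud\tau < \infty \qquad \textrm{for all $0 < \gamma < m/k$.}
\end{equation}
This is a low-codimension hypothesis: as soon as $\det Q_\tau$ changes sign, it forces $m \leq k$. Beyond it, sharp results have been obtained for special manifolds, such as the complete system $m = k(k+1)/2$ \cite{BL, Oberlin} and various structured or low-dimensional families \cite{Banner, CMP, DI}. See \cite{CLMP} for a recent account.

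It is natural to expect that $q_{k,m}$ is the correct exponent for every quadratic manifold which is \textit{well-curved} in the sense of Gressman \cite{Gressman2019}; compare \cite{DMV}. To the best of our knowledge, for general $k$ and $m$ this was not known even for generic $Q$.

\subsection{Orthonormal Fourier restriction in every codimension}

Frank--Sabin \cite{FS} extended the Stein--Tomas theorem for hypersurfaces to orthonormal systems. Cuenin--Denson--Hickman \cite{CDH1, CDH2} took up the same question for space curves, where the difficulty is again non-uniform decay, and conjectured that the Schatten exponents in $\R^n$ should be $r \leq q/2n$. For a $k$-dimensional manifold, the corresponding necessary condition is $r \leq kq/2n$. Our main result shows that, for generic $Q$, there are no further obstructions away from the endpoints.\footnote{We write $A \lesssim B$ if $A \leq CB$, where $C$ may depend on $k$, $m$, $Q$ and any exponents present, but on nothing else. We write $p'$ for the exponent conjugate to $p$, and $\fkS^p$ for the Schatten classes.}

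\begin{theorem}\label{thm: main}
Let $k \geq 1$ and $1 \leq m \leq k(k+1)/2$. There is a closed set $Z \subset \fkQ$ of Lebesgue measure zero such that the following holds for all $Q \in \fkQ \setminus Z$. For $q > q_{k,m}$ and $1 \leq r < kq/2n$, the inequality
\begin{equation}\label{eq: main}
  \Big\| \sum_j \nu_j |\cE_Q g_j|^2 \Big\|_{L^{q/2}(\R^n)} \lesssim \Big( \sum_j |\nu_j|^r \Big)^{1/r}
\end{equation}
holds for all orthonormal systems $(g_j)$ in $L^2(\Omega)$ and all complex coefficients $(\nu_j)$. In particular,
\begin{equation*}
  \|\cE_Q g\|_{L^q(\R^n)} \lesssim \|g\|_{L^2(\Omega)} \qquad \textrm{for all $q > 2 + 4m/k$.}
\end{equation*}
Conversely, for any $Q \in \fkQ$, the inequality \eqref{eq: main} fails if $q < q_{k,m}$ or $r > kq/2n$.
\end{theorem}

The main content is the range $k < m \leq k(k+1)/2$. For $m \leq k$, the analytic part of the proof is a combination of known arguments, which we include for completeness. The theorem does not cover the endpoints, nor every well-curved $Q$; see \S\ref{subsec: comments}.

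\subsection{Reduction to a Kakeya-type estimate}

In \cite{CDH2}, the orthonormal inequality for direction-separated wave packets is deduced from a Kakeya-type inequality. We show that, for quadratic manifolds, a reduction to a Kakeya-type inequality is available for \textit{all} orthonormal systems. The resulting hypothesis is a high-codimension counterpart of \eqref{eq: CM}.

Let $d \coloneqq \min\{k,m\}$. If $m > k$, let $M_Q(z)$ be the $k \times m$ matrix with columns $Q_1 z, \dots, Q_m z$. For $z \in \C^d$ and $L \in \mathrm{GL}_m(\C)$, define
\begin{equation}\label{eq: J}
  J_Q(L;z) \coloneqq
  \begin{cases}
    \det\big( M_Q(z) L L^* M_Q(z)^* \big)^{1/2} & \textrm{if $m > k$,} \\
    |\det Q_z| & \textrm{if $m \leq k$.}
  \end{cases}
\end{equation}
In the first case, the Cauchy--Binet formula shows that $J_Q(L;z)$ is the Euclidean norm of the vector of $k \times k$ minors of $M_Q(z)L$. In both cases, $J_Q(L;z)$ is homogeneous of degree $k$ in $z$ and in $Q$.

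\begin{definition}\label{dfn: adm}
We say $Q \in \fkQ$ is \textit{admissible} if
\begin{equation*}
  \sup_{L \in \mathrm{GL}_m(\R),\ |\det L| = 1} \ \int_{\{z \in \R^d : |z| \leq 1\}} J_Q(L;z)^{-\gamma}\, \ud z < \infty \qquad \textrm{for all $0 < \gamma < d/k$.}
\end{equation*}
\end{definition}

For $m \leq k$ this is precisely \eqref{eq: CM}. The positive part of Theorem~\ref{thm: main} follows from the next two results, which are proved in \S\ref{sec: analysis} and \S\ref{sec: generic}, respectively.

\begin{theorem}\label{thm: criterion}
If $Q$ is admissible, then \eqref{eq: main} holds for $q > q_{k,m}$ and $1 \leq r < kq/2n$.
\end{theorem}

\begin{theorem}\label{thm: generic}
Every $Q \in \fkQ$ outside a closed set of measure zero is admissible.
\end{theorem}

For Theorem~\ref{thm: criterion}, we apply the Hausdorff--Young inequality to the density in \eqref{eq: main}, in the $y$ variable only. This leaves a \textit{positive} Radon-like operator acting on a power of the ambiguity function, and the exponents fall exactly on the scaling line of a theorem of Gressman \cite{Gressman2024}. Applying Hausdorff--Young to a square goes back to the planar theory \cite{Zygmund}, and phase-space distributions have been used before to relate orthonormal and kinetic Strichartz estimates \cite{Sabin}.

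The difficulty in Theorem~\ref{thm: generic} is that the supremum in Definition~\ref{dfn: adm} is over a non-compact group, so that perturbation arguments do not apply directly. We complexify the problem and use Berndtsson's Pr\'ekopa theorem \cite{Berndtsson1998} twice. It first shows that, for a symmetric example, it suffices to test symmetric $L$. It then shows that one good example forces almost every $Q$ to be good. The first use is modelled on the convexity of the Ding functional \cite{Berndtsson2015}, and the second is in the spirit of the semicontinuity of complex singularity exponents \cite{DK}.

\section{Orthonormal Fourier restriction for admissible manifolds}\label{sec: analysis}

Here we prove Theorem~\ref{thm: criterion} and the necessary conditions in Theorem~\ref{thm: main}. By a limiting argument, we may assume the system $(g_j)$ is finite. We extend each $g_j$ by zero and write
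\begin{equation*}
  \rho \coloneqq \sum_j \nu_j |\cE_Q g_j|^2, \qquad p_* \coloneqq \frac{q_{k,m}}{2} = \frac{k+2m}{k}, \qquad r_* \coloneqq \frac{k p_*}{n} = \frac{k+2m}{k+m}.
\end{equation*}

\subsection{Preliminaries}

We require two ingredients.\medskip

\noindent \textit{The ambiguity function.} For $(\zeta,\eta) \in \R^k \times \R^k$, define
\begin{equation*}
  A \coloneqq \sum_j \nu_j A_j, \qquad A_j(\zeta,\eta) \coloneqq \int_{\R^k} g_j(v + \zeta/2)\, \overline{g_j(v - \zeta/2)}\, e^{2\pi i \eta \cdot v}\, \ud v.
\end{equation*}
These functions vanish unless $\zeta \in [-1,1]^k$. We have $|A_j| \leq 1$ by Cauchy--Schwarz, and the $A_j$ are orthonormal in $L^2(\R^{2k})$ by Plancherel's theorem. Interpolation gives the standard bound (compare \cite{Lieb})
\begin{equation}\label{eq: ambiguity}
  \|A\|_{L^{r'}(\R^{2k})} \leq \|\nu\|_{\ell^r} \qquad \textrm{for $1 \leq r \leq 2$.}
\end{equation}
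If we expand $|\cE_Q g_j|^2$ and write the two frequency variables as $v \pm \zeta/2$, then the quadratic part of the phase becomes $Q_\tau \zeta \cdot v$. Hence
\begin{equation}\label{eq: slice}
  \rho(y,\tau) = \int_{\R^k} e^{2\pi i y \cdot \zeta} A(\zeta, Q_\tau \zeta)\, \ud \zeta.
\end{equation}

\noindent \textit{A Kakeya-type inequality.} Suppose $m > k$. Given a non-negative $w \in C_c(\R^k)$, define
\begin{equation*}
  \cR G(\tau) \coloneqq \int_{\R^k} G(\zeta, Q_\tau \zeta)\, w(\zeta)\, \ud \zeta, \qquad \tau \in \R^m.
\end{equation*}
Since $Q_\tau \zeta = M_Q(\zeta)\tau$, this is a superposition of functions which are constant along $(m-k)$-planes in $\R^m$, with directions indexed by $\zeta$.

\begin{theorem}[Gressman \cite{Gressman2024}]\label{thm: Gressman}
Let $1 < b < \infty$, and suppose that $M_Q(\zeta)$ has rank $k$ for almost every $\zeta$. If
\begin{equation*}
  \sup_{L \in \mathrm{GL}_m(\R),\ |\det L| = 1} \int_{\R^k} w(\zeta)^{b'} J_Q(L;\zeta)^{-(b'-1)}\, \ud\zeta < \infty,
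\end{equation*}
then $\cR$ is bounded from $L^b(\R^{2k})$ to $L^{bm/k}(\R^m)$.
\end{theorem}

This is the linear case of the main theorem of \cite{Gressman2024}, for the incidence relation of codimension $k$ with polynomial defining function $\pi(\tau; \zeta,\eta) \coloneqq \eta - Q_\tau\zeta$. The coarea measure on each fibre is $\ud\zeta$, and the columns of $L$ are the unimodular basis in Gressman's testing condition. The proof rests on the polynomial method, as developed by Guth \cite{Guth} and Zhang \cite{Zhang}.

\subsection{High codimension}

In this case we obtain a family of mixed-norm estimates.

\begin{proposition}\label{prop: high}
Let $m > k$ and let $Q$ be admissible. For $2 \leq p \leq \infty$ and $2 < b < \infty$, define $r$ and $a$ by $r' = bp'$ and $a = mr'/k$. Then
\begin{equation*}
  \|\rho\|_{L^a_\tau L^p_y(\R^m \times \R^k)} \lesssim \|\nu\|_{\ell^r}.
\end{equation*}
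\end{proposition}

\begin{proof}
Fix $w$ equal to $1$ on $[-1,1]^k$, and let $G \coloneqq |A|^{p'}$. By \eqref{eq: slice} and the Hausdorff--Young inequality,
\begin{equation*}
  \|\rho(\,\cdot\,,\tau)\|_{L^p(\R^k)}^{p'} \leq \int_{\R^k} |A(\zeta, Q_\tau\zeta)|^{p'}\, \ud\zeta = \cR G(\tau).
\end{equation*}
As $b > 2$, we have $b' - 1 < 1 = d/k$. Admissibility and the homogeneity of $J_Q$ therefore give the hypotheses of Theorem~\ref{thm: Gressman}. Since $a/p' = bm/k$, it follows that
\begin{equation*}
  \|\rho\|_{L^a_\tau L^p_y} \leq \|\cR G\|_{L^{bm/k}}^{1/p'} \lesssim \|G\|_{L^b}^{1/p'} = \|A\|_{L^{r'}}.
\end{equation*}
Finally, $r' > 2$, so \eqref{eq: ambiguity} applies.
\end{proof}

Given $p_* < p < \infty$, we may take $b \coloneqq k(p-1)/m > 2$. Then $a = p$, and
\begin{equation}\label{eq: high diag}
  \|\rho\|_{L^p(\R^n)} \lesssim \|\nu\|_{\ell^r} \qquad \textrm{for $r' = kp/m$.}
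\end{equation}

\subsection{Low codimension}

We now combine Mockenhaupt's analytic family \cite{Mockenhaupt} with the Schatten space interpolation of Frank--Sabin \cite{FS}.

\begin{proposition}\label{prop: low}
Let $m \leq k$ and let $Q$ be admissible. For $p_* < p < \infty$ and $r' = 2p'$, we have $\|\rho\|_{L^p(\R^n)} \lesssim \|\nu\|_{\ell^r}$.
\end{proposition}

\begin{proof}
Write $p = 1 + 2\beta$, so that $\beta > m/k$, and let $\Lambda(\tau) \coloneqq \det(\mathrm{Id} + Q_\tau^2)^{1/2}$. We first show that $\Lambda^{-\beta} \in L^1(\R^m)$. The map $\tau \mapsto Q_\tau$ is injective. Indeed, otherwise $\det Q_\tau$ would be a form of degree $k$ in at most $m-1$ variables, contradicting \eqref{eq: CM}. Hence $\Lambda(\tau) \gtrsim |\tau|$, and also $\Lambda(\tau) \geq \max\{1, |\det Q_\tau|\}$. By Chebyshev's inequality, \eqref{eq: CM} and scaling,
\begin{equation*}
  |\{\Lambda \leq \lambda\}| \leq \lambda^\gamma \int_{|\tau| \lesssim \lambda} |\det Q_\tau|^{-\gamma}\, \ud\tau \lesssim \lambda^{\gamma + m - k\gamma} \qquad \textrm{for $\lambda \geq 1$ and $0<\gamma < m/k$.}
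\end{equation*}
The exponent tends to $m/k < \beta$ as $\gamma \to m/k$, which gives the claim.

Let $T_z$ be convolution on $\R^n$ with $\Lambda(\tau)^z K(y,\tau)$, where
\begin{equation*}
  K(y,\tau) \coloneqq \int_{\R^k} e^{2\pi i (y \cdot \xi + \frac12 Q_\tau \xi \cdot \xi)} e^{-\pi|\xi|^2}\, \ud\xi .
\end{equation*}
Evaluating the Gaussian integral gives $|K| \leq \Lambda^{-1/2}$, so $T_z \colon L^1 \to L^\infty$ with norm at most $1$ when $\operatorname{Re} z = 1/2$. When $\operatorname{Re} z = -\beta$, the multiplier of $T_z$ is bounded by $\|\Lambda^{-\beta}\|_{L^1}$, so $T_z$ is uniformly bounded on $L^2$. By \cite[Proposition 1]{FS}, these two bounds imply
\begin{equation*}
  \|W T_0 \overline{W}\|_{\fkS^{2p'}} \lesssim \|W\|_{L^{2p'}(\R^n)}^2, \qquad \textrm{since } p' = \frac{\beta + 1/2}{\beta}.
\end{equation*}
As $\chi_\Omega \lesssim e^{-\pi|\cdot|^2}$, we have $0 \leq \cE_Q \cE_Q^* \lesssim T_0$ as quadratic forms. H\"older's inequality for Schatten classes now gives
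\begin{equation*}
  \int_{\R^n} |\rho| |W|^2 \leq \|\nu\|_{\ell^r} \|W \cE_Q \cE_Q^* \overline{W}\|_{\fkS^{r'}} \lesssim \|\nu\|_{\ell^r} \big\||W|^2\big\|_{L^{p'}},
\end{equation*}
and the result follows by duality.
\end{proof}

\subsection{Combining the estimates}

\begin{proof}[Proof (of Theorem~\ref{thm: criterion})]
In both \eqref{eq: high diag} and Proposition~\ref{prop: low}, the exponent $r$ tends to $r_*$ as $p \downarrow p_*$. Let $p \coloneqq q/2 > p_*$ and $r < kp/n = r_* p/p_*$. We may then choose $p_0 \in (p_*, p)$, and a corresponding exponent $r_0$, such that $r_0 p/p_0 \geq r$ and
\begin{equation*}
  \|\rho\|_{L^{p_0}} \lesssim \|\nu\|_{\ell^{r_0}}.
\end{equation*}
Bessel's inequality gives $\|\rho\|_{L^\infty} \leq \|\nu\|_{\ell^\infty}$. For a fixed orthonormal system the map $\nu \mapsto \rho$ is linear, so the Riesz--Thorin theorem yields $\|\rho\|_{L^p} \lesssim \|\nu\|_{\ell^{r_0p/p_0}} \leq \|\nu\|_{\ell^r}$.
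\end{proof}

\subsection{Necessary conditions}

Both examples are standard. If $g$ is the indicator of $B(0,\delta)$ and $c > 0$ is small, then $|\cE_Q g| \gtrsim \delta^k$ for $|y| \leq c\delta^{-1}$ and $|\tau| \leq c\delta^{-2}$. Thus \eqref{eq: main} implies $\delta^{k - (k+2m)/q} \lesssim \delta^{k/2}$ as $\delta \to 0$, that is, $q \geq q_{k,m}$.

Next take $g_j(\xi) \coloneqq e^{2\pi i j \cdot \xi}$ and $\nu_j \coloneqq 1$ for $j \in \Z^k$ with $|j| \leq \lambda$, and let $P$ be the orthogonal projection onto the span of these functions. Write $\cE_Q g(x) = \langle g, e_x \rangle$, so that $\rho(x) = \|Pe_x\|_2^2$. Fix a smooth function $\chi$ with integral $1$, supported in the interior of $\Omega$. Then
\begin{equation*}
  \|(\mathrm{Id} - P)(\chi e_x)\|_2 \lesssim \lambda^{-1}\|\nabla(\chi e_x)\|_2 \lesssim \lambda^{-1}(1 + |x|).
\end{equation*}
For $\lambda$ large and $|x| \leq c\lambda$, this gives $|\langle Pe_x, \chi e_x\rangle| \geq 1/2$ and hence $\rho(x) \gtrsim 1$. Thus \eqref{eq: main} implies $\lambda^{2n/q} \lesssim \lambda^{k/r}$, that is, $r \leq kq/2n$.

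\section{Generic quadratic manifolds are admissible}\label{sec: generic}

It remains to prove Theorem~\ref{thm: generic}. We work in the complexification $\fkQ_\C$ of $\fkQ$, on which \eqref{eq: J} still makes sense, and return to real variables in \S\ref{subsec: real}.

\subsection{A plurisubharmonic functional}

Let $\bbB$ be the unit ball of $\C^d$. For $Q \in \fkQ_\C$ and $L \in \mathrm{GL}_m(\C)$, define
\begin{equation*}
  \Psi(Q,L) \coloneqq -\log \int_{\bbB} e^{-J_Q(L;z)^2}\, \ud z \qquad \textrm{and} \qquad \psi(Q) \coloneqq \inf_{|\det L| = 1} \Psi(Q,L).
\end{equation*}
The function $\Psi$ is continuous and bounded below, and depends on $L$ only through $H \coloneqq LL^*$. When convenient we write $\Psi(Q;H)$. We use the following two results.

\begin{theorem}[Berndtsson \cite{Berndtsson1998}]\label{thm: Berndtsson}
Let $U \subseteq \C^N$ be open. Suppose $\varphi(u,z)$ is plurisubharmonic on $U \times \bbB$ and $\varphi(u, e^{i\theta}z) = \varphi(u,z)$ for all $\theta \in \R$. Then $u \mapsto -\log \int_\bbB e^{-\varphi(u,z)}\, \ud z$ is plurisubharmonic on $U$.
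\end{theorem}

\begin{theorem}[Wiener--Masani \cite{WM}]\label{thm: WM}
Let $H$ be a measurable function on the unit circle with values in the positive definite matrices, with $H$ and $H^{-1}$ bounded. There is a holomorphic matrix-valued function $L$ on the unit disc, with $L$ and $L^{-1}$ bounded, whose radial limits satisfy $LL^* = H$ almost everywhere.
\end{theorem}

Now $J_Q(L;z)^2$ is a sum of squared moduli of polynomials in $(Q,L,z)$, each homogeneous in $z$. By Theorem~\ref{thm: Berndtsson}, $\Psi$ is therefore plurisubharmonic in $(Q,L)$. The next lemma is an instance of the Kiselman--Loeb minimum principle \cite{Kiselman, Loeb}; we give a direct proof.

\begin{lemma}\label{lem: psh}
The function $\psi$ is plurisubharmonic on $\fkQ_\C$, and
\begin{equation}\label{eq: growth}
  \psi(Q) \leq 2d \log^+ |Q| + C,
\end{equation}
where $C$ depends only on $k$ and $m$. Moreover, for every $Q$ the limit
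\begin{equation*}
  \sigma(Q) \coloneqq \lim_{\lambda \to +\infty} \frac{\psi(\lambda Q)}{\log \lambda}
\end{equation*}
exists and is at most $2d$.
\end{lemma}

\begin{proof}
As an infimum of continuous functions, $\psi$ is upper semicontinuous. Let $u \mapsto Q(u)$ be an affine map $\C \to \fkQ_\C$, and let $L_1, L_2, \dots$ be dense in $\{|\det L| = 1\}$. Given $N$, choose for each $\theta$ the first $i \leq N$ which minimises $\Psi(Q(e^{i\theta}), L_i)$, and let $H(e^{i\theta}) \coloneqq L_iL_i^*$. Let $L(u)$ be the factorisation of $H$ from Theorem~\ref{thm: WM}.

Both $\det L(u)$ and its reciprocal are bounded holomorphic functions with unimodular boundary values, so $|\det L(u)| \equiv 1$. The function $\Psi(Q(u), L(u))$ is bounded and subharmonic on the disc, and so
\begin{equation*}
  \psi(Q(0)) \leq \Psi(Q(0), L(0)) \leq \frac{1}{2\pi} \int_0^{2\pi} \min_{l \leq N} \Psi(Q(e^{i\theta}), L_l)\, \ud\theta.
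\end{equation*}
Letting $N \to \infty$ gives the sub-mean value inequality for $\psi$.

For \eqref{eq: growth}, take $L = \mathrm{Id}$. Then $J_Q(L;z)$ is bounded by a dimensional constant on the ball $|z| \leq \min\{1, |Q|^{-1}\}$ in $\C^d$. Finally, $\lambda \mapsto \psi(\lambda Q)$ is subharmonic and radial on $\C$, and hence convex in $\log|\lambda|$. The limit therefore exists, and it is at most $2d$ by \eqref{eq: growth}.
\end{proof}

We also need to know that symmetric $H$ suffice for symmetric $Q$.

\begin{lemma}\label{lem: symm}
Let $\Gamma$ be a group of diagonal $m \times m$ matrices with diagonal entries $\pm 1$. Suppose $\Psi(Q; \Sigma H \Sigma) = \Psi(Q;H)$ for all $\Sigma \in \Gamma$ and all $H$. Then the infimum defining $\psi(Q)$ may be restricted to those $H$ which commute with $\Gamma$.
\end{lemma}

\begin{proof}
Given positive definite $H_0$ and $H_1$, write $H_0 = LL^*$ and $H_1 = Le^{2X}L^*$ with $X$ Hermitian. The function $u \mapsto \Psi(Q, Le^{uX})$ is subharmonic and depends only on $\operatorname{Re} u$, so it is convex. Consequently, the geometric mean $H_0 \# H_1 \coloneqq Le^{X}L^*$ satisfies
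\begin{equation*}
  \Psi(Q; H_0 \# H_1) \leq \tfrac12 \Psi(Q;H_0) + \tfrac12 \Psi(Q;H_1).
\end{equation*}
The geometric mean is symmetric in its arguments and commutes with congruences. Thus, if $\det H = 1$ and $\Sigma \in \Gamma$, then $H \# (\Sigma H \Sigma)$ has determinant $1$ and commutes with $\Sigma$, and it gives a value of $\Psi$ no larger than $H$ does. It also commutes with every element of $\Gamma$ which commutes with $H$. We apply this to each $\Sigma \in \Gamma$ in turn.
\end{proof}

\subsection{An explicit example}

The heart of the matter is the following.

\begin{proposition}\label{prop: example}
There exists $Q^\circ \in \fkQ$ with $\sigma(Q^\circ) = 2d$.
\end{proposition}

For $0 \leq \ell \leq k$, fix a real $k \times \ell$ matrix $D$ whose $\ell \times \ell$ minors are all non-zero; for instance, $D_{ai} \coloneqq a^{i}$. Our example will consist of $\ell$ diagonal forms, given by the columns of $D$, together with the monomials indexed by the edges of a graph. We first deal with the combinatorics.\medskip

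\noindent \textit{Selections.} Let $E$ be the edge set of a simple graph on $[k] \coloneqq \{1,\dots,k\}$. A \textit{selection} is a map $\phi \colon [k] \to [k]$ such that every cycle of $\phi$ has odd length and, for each $a$, either $\phi(a) = a$ or $\{a, \phi(a)\} \in E$. We write $I = I(\phi)$ for its set of fixed points, and
\begin{equation*}
  F = F(\phi) \coloneqq \big\{\{a,\phi(a)\} : a \notin I\big\}.
\end{equation*}
Since $\phi$ has no $2$-cycles, $F$ consists of $k - |I|$ distinct edges. For $h \in \mathrm{GL}_\ell(\C)$ and $I \subseteq [k]$, let $(Dh)_I$ be the submatrix of $Dh$ with rows in $I$, and set
\begin{equation*}
  V_I(h) \coloneqq \det\big((Dh)_I (Dh)_I^*\big)^{1/2}.
\end{equation*}
Empty determinants are equal to $1$.

\begin{lemma}\label{lem: graph}
Let $k < m \leq k(k+1)/2$. There exist a regular graph on $[k]$ with $\ell \coloneqq m - |E| \in [0,k]$, and a random selection with $|I| \leq \ell$, such that:
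\begin{enumerate}[i)]
  \item $\bbP(e \in F) = k/m$ for every $e \in E$;
  \item $\bbP(a \in I) = \ell/m$ for every $a \in [k]$;
  \item $\bbE \log V_I(h) \geq (k/m)\log|\det h| - C$ for all $h \in \mathrm{GL}_\ell(\C)$, with $C$ independent of $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent \textit{Step 1: Reduction to selections without fixed points.} Suppose we have a regular graph with $m - k \leq |E| \leq m$, and a random selection $\phi_0$ without fixed points which uses each edge with probability $k/|E|$. With probability $1 - k/m$, let $\phi \coloneqq \phi_0$. Otherwise, choose a uniformly random $\ell$-element set $I \subseteq [k]$, independently of $\phi_0$, and modify $\phi_0$ so that it fixes each point of $I$. The result is a selection, and
\begin{equation*}
  \bbP(e \in F) = \frac{k}{|E|}\Big(1 - \frac km \cdot \frac \ell k\Big) = \frac km, \qquad \bbP(a \in I) = \frac km \cdot \frac \ell k = \frac \ell m.
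\end{equation*}
Property iii) holds because $V_I(h) \gtrsim |\det h|$ whenever $|I| = \ell$.\medskip

\noindent \textit{Step 2: Construction of $\phi_0$.} Let $k \geq 3$. For $1 \leq j \leq k/2$, let $C_j$ be the graph on $\Z/k\Z$ which joins $a$ to $a \pm 1, \dots, a \pm j$. It has $jk$ edges if $j < k/2$, and is complete if $j = k/2$. As $j$ varies, the intervals $[|E|, |E| + k]$ cover $[k, k(k+1)/2]$.

If $k$ is odd, we take $\phi_0(a) \coloneqq a + l$, with $l$ uniformly distributed in $\{1,\dots,j\}$. If $k \geq 6$ is even and $j = 1$, we replace $C_1$ by the disjoint union of a triangle and a $(k-3)$-cycle, and let $\phi_0$ rotate both.

Suppose now that $k$ is even and $j \geq 2$, and let $\kappa$ be the degree of $C_j$. Consider the matroid on $E$ represented by the vectors $e_a + e_b \in \R^k$ for $\{a,b\} \in E$. A connected set of edges $F$ with vertex set $S$ has rank $|S| - 1$ if it is bipartite, and rank $|S|$ otherwise. The bases are the spanning subgraphs in which each component contains exactly one cycle, of odd length. Orienting each cycle, and directing the other edges towards it, we see that every basis is $F(\phi_0)$ for a selection $\phi_0$ without fixed points.

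By Edmonds' description of the base polytope \cite{Edmonds}, the constant vector with entries $k/|E| = 2/\kappa$ is an average of indicators of bases provided that $|F| \leq (\kappa/2) \operatorname{rank} F$ for every connected $F$. There are three cases.
\begin{itemize}
  \item If $F$ is not bipartite, then $|F| \leq \kappa|S|/2$ by regularity.
  \item If $F$ is bipartite and $|S| < k$, then at least $\kappa$ edges of $E$ leave $S$, because a connected vertex-transitive graph of degree $\kappa$ is $\kappa$-edge-connected \cite[\S3.3]{GR}. Hence $|F| \leq \kappa(|S| - 1)/2$.
  \item If $F$ is bipartite and $|S| = k$, then $F$ misses an edge of each of the $k$ triangles $\{a,a+1,a+2\}$, and each edge lies in at most two of these. Hence $|F| \leq \kappa k/2 - k/2 \leq \kappa(k-1)/2$.
\end{itemize}
This settles all pairs $(k,m)$ other than $(2,3)$ and $(4,5)$.\medskip

\noindent \textit{Step 3: The two remaining cases.} Let $E$ be a perfect matching, and let $\phi$ send each $a \notin I$ to its partner. We use the standard inequality $V_I V_{I'} \geq V_{I \cup I'} V_{I \cap I'}$ for Gram determinants.

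If $(k,m) = (2,3)$, then $\ell = 2$. Let $I$ be $\{1\}$, $\{2\}$ or $\{1,2\}$, each with probability $1/3$. Properties i) and ii) are immediate, and iii) follows from $V_1V_2 \geq V_{12} \gtrsim |\det h|$.

If $(k,m) = (4,5)$, then $\ell = 3$ and we take $E \coloneqq \{\{1,2\},\{3,4\}\}$. Let $I$ be each of the pairs $\{1,3\}$, $\{1,4\}$, $\{2,3\}$, $\{2,4\}$ with probability $3/20$, and each of the four triples with probability $1/10$. Then $\bbP(e \in F) = 4/5$ and $\bbP(a \in I) = 3/5$, as required. Furthermore,
\begin{equation*}
  V_{13}V_{14}V_{23} \geq V_{134}V_1V_{23} \geq V_{134}V_{123} \gtrsim |\det h|^2,
\end{equation*}
and likewise for any three of the four pairs. Hence $V_{13}V_{14}V_{23}V_{24} \gtrsim |\det h|^{8/3}$. Since $\frac{3}{20}\cdot\frac83 + \frac{4}{10} = \frac45$, property iii) follows.
\end{proof}

\begin{proof}[Proof (of Proposition~\ref{prop: example})]
Let $0 < \gamma < d/k$. Since $e^{-x} \leq x^{-\gamma}$ for $x > 0$, we have
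\begin{equation}\label{eq: ex 1}
  e^{-\Psi(\lambda Q^\circ, L)} \leq \lambda^{-2k\gamma} \int_\bbB J_{Q^\circ}(L;z)^{-2\gamma}\, \ud z \qquad \textrm{for $\lambda > 0$.}
\end{equation}
It suffices to bound the integral on the right uniformly, over a class of $L$ large enough to compute $\psi(\lambda Q^\circ)$. Indeed, this gives $\sigma(Q^\circ) \geq 2k\gamma$, and we may let $\gamma \to d/k$.

If $m \leq k$, take $\ell \coloneqq m$ and $Q^\circ_z \coloneqq \diag(Dz)$. Then $|\det Q^\circ_z|^{m/k}$ is the geometric mean of the products $\prod_{a \in I}|(Dz)_a|$ over the $m$-element sets $I \subseteq [k]$. Each of these is a product of $m$ independent linear forms on $\C^m$. As $\gamma k/m < 1$, the integral in \eqref{eq: ex 1} is finite by H\"older's inequality. From now on, suppose $m > k$.\medskip

\noindent \textit{Step 1: The example and its symmetries.} Take $E$, $\ell$ and $\phi$ from Lemma~\ref{lem: graph}. Let $Q^\circ$ consist of the matrices $e_ae_b^\top + e_be_a^\top$ for $\{a,b\} \in E$, followed by the $\ell$ diagonal matrices whose diagonals are the columns of $D$.

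For $S = \diag(s_1,\dots,s_k)$ with $s_a = \pm1$, we have $M_{Q^\circ}(Sz) = S M_{Q^\circ}(z) \Sigma$. Here $\Sigma$ is diagonal, with entry $s_as_b$ at the edge $\{a,b\}$ and entry $1$ in the last $\ell$ places. The change of variables $z \mapsto Sz$ shows that Lemma~\ref{lem: symm} applies to $\lambda Q^\circ$. The characters $S \mapsto s_as_b$ are distinct and non-trivial, so it suffices to consider
\begin{equation*}
  L = \diag(t_e)_{e \in E} \oplus h, \qquad t_e > 0, \quad h \in \mathrm{GL}_\ell(\C), \quad |\det h| \prod_{e \in E} t_e = 1.
\end{equation*}

\noindent \textit{Step 2: One minor for each selection.} Fix a value of $\phi$. By the Cauchy--Binet formula, there is a set $U \subseteq [\ell]$ with $|U| = |I|$ and $|\det (Dh)_{I,U}| \gtrsim V_I(h)$. Consider the $k \times k$ minor of $M_{Q^\circ}(z)L$ with columns indexed by $F$ and $U$. If we multiply row $a$ by $z_a$ for each $a$, then the column of an edge $e = \{a,b\}$ becomes $t_e z_az_b(e_a + e_b)$. Writing $w_a \coloneqq z_a^2$, the minor is therefore equal to
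\begin{equation*}
  \prod_{e \in F} t_e \cdot \prod_{a=1}^k z_a^{\deg_F(a) - 1} \cdot \Delta(w), \qquad \Delta(w) \coloneqq \sum_{|I'| = |I|} \pm \det (Dh)_{I',U} \det N_{[k] \setminus I'} \prod_{a \in I'} w_a.
\end{equation*}
Here $N$ is the matrix with columns $e_a + e_b$ for $\{a,b\} \in F$, its subscript indicates a choice of rows, and we have used the Laplace expansion.

Index the edges of $F$ by the vertices $a \notin I$. Then $N_{[k] \setminus I} = \mathrm{Id} + P$, where $P$ is the $0$--$1$ matrix of the partial map which $\phi$ induces on $[k] \setminus I$. All cycles of $\phi$ are odd, so $\det(\mathrm{Id} + P) = 2^c$, where $c$ is the number of cycles in $[k] \setminus I$. Thus the coefficient of $\prod_{a \in I} w_a$ in $\Delta$ has modulus $\gtrsim V_I(h)$. Let $\Delta_\phi$ be $\Delta$ divided by this coefficient, and define
\begin{equation*}
  W_\phi(z) \coloneqq |\Delta_\phi(w)| \prod_{a \notin I} |z_a| \prod_{a \in I} |z_a|^{-1}.
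\end{equation*}
Since $J_{Q^\circ}(L;z)$ dominates each minor,
\begin{equation}\label{eq: ex 2}
  J_{Q^\circ}(L;z) \gtrsim V_I(h) \prod_{e \in F} t_e \cdot \prod_{a=1}^k |z_a|^{\deg_F(a) + 2\chi_I(a) - 2} \cdot W_\phi(z).
\end{equation}

\noindent \textit{Step 3: Averaging.} We take the geometric mean of \eqref{eq: ex 2} with respect to the law of $\phi$. By properties i) and iii), the first two factors contribute at least a constant multiple of $(|\det h| \prod_e t_e)^{k/m} = 1$. The graph is regular of degree $2|E|/k$, so properties i) and ii) give
\begin{equation*}
  \bbE\big[\deg_F(a) + 2\chi_I(a) - 2\big] = \frac{2|E|}{k}\cdot\frac km + \frac{2\ell}{m} - 2 = 0.
\end{equation*}
Hence $J_{Q^\circ}(L;z) \gtrsim \exp(\bbE \log W_\phi(z))$ almost everywhere. By H\"older's inequality, it remains to show that, for $\gamma < 1$,
\begin{equation}\label{eq: ex 3}
  \int_{\bbB} W_\phi(z)^{-2\gamma}\, \ud z \lesssim 1
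\end{equation}
uniformly in $\phi$ and $h$.\medskip

\noindent \textit{Step 4: Integration.} For $u, u_0 \in \C$ we have $|u| \leq \max\{|u - u_0|, |u + u_0|\}$, and so $|u|/|u^2 - u_0^2| \leq 1/\min\{|u - u_0|, |u + u_0|\}$. It follows that
\begin{equation*}
  \int_{\{u \in \C : |u| < 1\}} |u|^{2\gamma} |\alpha u^2 + \beta|^{-2\gamma}\, \ud u \lesssim |\alpha|^{-2\gamma} \qquad \textrm{for all $\alpha \in \C \setminus \{0\}$, $\beta \in \C$.}
\end{equation*}
The polynomial $\Delta_\phi$ is affine in each $w_a$. We enlarge $\bbB$ to the unit polydisc and integrate successively in the variables $z_a$ with $a \in I$. By the last display, each integration replaces the polynomial by its derivative in $w_a$. At the end we are left with the coefficient of $\prod_{a \in I} w_a$, which is $1$, because $\Delta_\phi$ is homogeneous of degree $|I|$. The remaining integrand $\prod_{a \notin I}|z_a|^{-2\gamma}$ is integrable, which proves \eqref{eq: ex 3}.
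\end{proof}

\subsection{From one example to almost every example}

\begin{proposition}\label{prop: ae}
We have $\sigma(Q) = 2d$ for Lebesgue almost every $Q \in \fkQ$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop: example}, we may choose $\lambda_j \geq \exp(2^j)$ such that the plurisubharmonic functions
\begin{equation*}
  v_j(Q) \coloneqq \frac{\psi(\lambda_j Q)}{\log \lambda_j} - 2d, \qquad j \geq 1,
\end{equation*}
satisfy $v_j(Q^\circ) \geq -2^{-j}$. By \eqref{eq: growth}, we have $v_j(Q) \leq 2^{-j}(2d\log^+|Q| + C)$. On each ball, after subtracting a summable sequence of constants, $v \coloneqq \sum_j v_j$ is therefore a decreasing limit of plurisubharmonic functions. Since $v(Q^\circ) \geq -1$, the function $v$ is plurisubharmonic on $\fkQ_\C$ and not identically $-\infty$. If $v(Q) > -\infty$, then $v_j(Q) \to 0$, and so $\sigma(Q) = 2d$.

It remains to recall that a plurisubharmonic function on $\C^N$ which equals $-\infty$ on a subset of $\R^N$ of positive measure is identically $-\infty$. For $N = 1$ this holds because polar sets have zero length. The general case follows by Fubini's theorem and induction on $N$.
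\end{proof}

\subsection{Return to real variables}\label{subsec: real}

The last ingredient compares real and complex sublevel sets, with constants independent of the coefficients.

\begin{lemma}\label{lem: real}
Let $\varepsilon > 0$ and $t > 0$, let $P \colon \C^d \to \C^N$ be a polynomial map of degree at most $k$, and let $v$ be the measure of
\begin{equation*}
  Y \coloneqq \{x \in \R^d : |x| \leq 1/2,\ |P(x)| \leq t\}.
\end{equation*}
Then $v^{2+\varepsilon} \leq C\, |\{z \in \bbB : |P(z)| \leq Ct\}|$, where $C$ depends only on $d$, $k$ and $\varepsilon$.
\end{lemma}

\begin{proof}
We may assume $t = 1$ and $v > 0$. In this proof, implicit constants depend only on $d$, $k$ and $\varepsilon$. By the multivariate Remez inequality \cite{BG}, we have $|P| \lesssim v^{-k}$ on the real unit ball, and hence also $|\nabla P| \lesssim v^{-k}$ there.

Fix an integer $s \geq 2 + 2dk/\varepsilon$. The set $Y$ is defined by two real polynomial inequalities of bounded degree. By the Yomdin--Gromov lemma \cite{Gromov, Yomdin} (see also \cite{PW}), it is the union of the images of $O(1)$ maps from open unit cubes of dimension at most $d$, whose derivatives of order at most $s$ are bounded by $1$. One of these images has measure $\gtrsim v$. Thus there exist such a map $\Phi \colon (0,1)^d \to Y$ and a point $u_0$ with $|\det \Phi'(u_0)| \gtrsim v$.

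Let $\delta \coloneqq c v^{\varepsilon/2d}$ with $c > 0$ small, and let $\Box \subset (0,1)^d$ be a cube of side $\delta$ containing $u_0$. Let $\widetilde\Phi$ be the Taylor polynomial of $\Phi$ at $u_0$ of degree $s - 1$. On $\Box$ we have $|\Phi - \widetilde\Phi| \lesssim \delta^s \lesssim v^k$, and therefore $|P \circ \widetilde\Phi| \lesssim 1$. Since $P \circ \widetilde\Phi$ is a polynomial of bounded degree, the same bound holds, up to a constant, on the complex ball $B \coloneqq \{u \in \C^d : |u - u_0| < \delta\}$. For $c$ small, we also have $\widetilde\Phi(B) \subset \bbB$.

By B\'ezout's theorem, $\widetilde\Phi$ is boundedly many-to-one away from its critical set. The area formula and the sub-mean value inequality now give
\begin{equation*}
  |\widetilde\Phi(B)| \gtrsim \int_B |\det \widetilde\Phi'|^2 \gtrsim \delta^{2d} |\det \Phi'(u_0)|^2 \gtrsim v^{2+\varepsilon}. \qedhere
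\end{equation*}
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm: generic})]
Let $Q \in \fkQ$ satisfy $\sigma(Q) = 2d$, and let $\varepsilon > 0$ be small. For $|\det L| = 1$ and $t > 0$, homogeneity in $Q$ gives
\begin{equation*}
  |\{z \in \bbB : J_Q(L;z) \leq t\}| \leq e^{1 - \psi(t^{-1/k}Q)} \lesssim t^{2d/k - \varepsilon},
\end{equation*}
uniformly in $L$. Now $J_Q(L;\,\cdot\,)$ is the norm of a polynomial map of degree $k$. Applying Lemma~\ref{lem: real} and adjusting $\varepsilon$, we obtain
\begin{equation}\label{eq: sublevel}
  \sup_{L \in \mathrm{GL}_m(\R),\ |\det L| = 1} |\{x \in \R^d : |x| \leq 1/2,\ J_Q(L;x) \leq t\}| \lesssim t^{d/k - \varepsilon} \qquad \textrm{for $0 < t \leq 1$,}
\end{equation}
for every $\varepsilon > 0$. By the layer cake formula and homogeneity in $x$, the condition \eqref{eq: sublevel} is equivalent to admissibility. Proposition~\ref{prop: ae} thus shows that the set of non-admissible $Q$ has measure zero.

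Finally, the volumes of the members of a bounded semialgebraic family form a function definable in the o-minimal structure $\R_{\mathrm{an,exp}}$ \cite{CLR, DMM}. The set of $Q$ for which \eqref{eq: sublevel} fails for some $\varepsilon > 0$ is therefore definable in this structure. A definable set of measure zero has positive codimension, and so does its closure. We take $Z$ to be this closure.
\end{proof}

\subsection{Comments and further results}\label{subsec: comments}

The matrices $Q^\circ$ are real and satisfy $\sigma(Q^\circ) = 2d$, so the last proof shows that they are admissible. For every $k$ and $m$ we therefore have an explicit manifold satisfying the conclusion of Theorem~\ref{thm: main}.

Proposition~\ref{prop: high} also contains Strichartz estimates off the diagonal. For instance, if $m > k$ and $Q$ is admissible, then the case $p = \infty$ gives
\begin{equation*}
  \|\cE_Q g\|_{L^a_\tau L^\infty_y} \lesssim \|g\|_{L^2(\Omega)} \qquad \textrm{for all $a > 4m/k$.}
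\end{equation*}
Knapp's example shows that this fails for $a < 4m/k$.

Three questions are not settled here. First, we do not obtain the endpoints $q = q_{k,m}$ and $r = kq/2n$. For $m > k$, these correspond to the exponent $\gamma = 1$ in Definition~\ref{dfn: adm}, where the integral diverges by homogeneity. Second, not every well-curved $Q$ is admissible: the cross product on $\R^3 \times \R^3$ is well-curved, but has $\det Q_\tau \equiv 0$. Third, the identity \eqref{eq: slice} uses the fact that the manifold is exactly quadratic, so our argument does not apply as it stands to smooth perturbations, or to codimension $m > k(k+1)/2$.

\end{document}
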